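\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\T}{\mathbf{T}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\Gm}{\mathbf{G}_{\mathrm m}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\et}{\textup{\'et}}
\newcommand{\tube}[1]{\mathopen{]}#1\mathclose{[}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
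\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{thmintro}{Theorem}
\newtheorem{corintro}[thmintro]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Formal fibres]{On the homotopy type of the formal fibres of a non-archimedean analytic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a reduced equidimensional strictly affinoid space, or projective variety, over an algebraically closed non-archimedean field. We make no assumption on its singularities or on the residue characteristic~$p$. We prove that $X$ has a cofinal family of formal models whose formal fibres are all topologically acyclic and simply connected, and have the prime-to-$p$ \'etale cohomology of a torus. In the algebraic case, the formal fibres are contractible and the nearby cycles have the same form as for a semistable model.
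\end{abstract}

\maketitle

The subject of this paper is the formal fibres of a non-archimedean analytic space, that is, the sets of points that reduce to a given closed point of a formal model. They are the non-archimedean counterparts of Milnor fibres (\textit{cf.}~\cite{NS07}). We regard them as Berkovich spaces (\textit{cf.}~\cite{Ber90,Ber93}), so that they have both \'etale cohomology and an underlying topological space.

On an arbitrary model, formal fibres can be complicated. For instance, if $0<|\varpi|<1$ and $|2|=1$, the formal fibre of the curve $y^2=x(x-\varpi)(x-\varpi^2)$ at the origin contains a loop. One may ask how simple they can be made by blowing up the model. In degree~$0$ the answer is known in all dimensions. The reduced fibre theorem~\cite{BGR84,BLR95} provides models with reduced special fibre, and S.~Bosch~\cite{Bos77} proved that their formal fibres are connected. J.~Poineau~\cite{Poi14} extended the latter result and applied it to the variation of connected components that underlies the ramification theory of A.~Abbes and T.~Saito~\cite{AS02}. In higher degrees, the expected answer for smooth spaces comes from the semistable reduction conjecture, which is open in positive residue characteristic. It predicts formal fibres that are products of discs and polyhedral domains of tori.

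We show that this prediction holds up to homotopy, unconditionally, and for singular spaces as well. Throughout, $K$ is an algebraically closed field, complete for a non-trivial ultrametric absolute value, and $p\ge1$ is the characteristic exponent of its residue field. Set $R_d=K^\circ\langle t_1,\dots,t_d\rangle$. A \emph{model} is a reduced $K^\circ$-flat scheme~$\cX$ that is projective over some~$R_d$. Its generic fibre~$X$ is viewed as a compact analytic space. Every reduced strictly affinoid space and every reduced projective scheme over~$K$ arises in this way.

\begin{thmintro}\label{thm:main}
Let $\cX$ be a model with equidimensional generic fibre. There exists an admissible blow-up of~$\cX$, with reduced special fibre, each of whose formal fibres~$T$ has the following properties.
\begin{enumerate}[\rm(i)]
\item The topological space~$T$ has the integral cohomology of a point and carries no non-trivial torsor under a discrete group. If $\cX$ is projective over~$K^\circ$, then $T$ is contractible.
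\item There is a morphism $T\to\Gm^r$, for some $r\ge0$, that induces isomorphisms $H^*_\et(\Gm^r,\Z/n)\simeq H^*_\et(T,\Z/n)$ for all $n$ prime to~$p$.
\end{enumerate}
\end{thmintro}

The result holds simultaneously for a space and a finite cover of it, however wildly ramified.

\begin{thmintro}\label{thm:cover}
Let moreover $Y\to X$ be a finite morphism. The blow-up can be chosen so that every connected component~$T'$ of the preimage in~$Y$ of a formal fibre~$T$ also satisfies {\rm(i)} and~{\rm(ii)}.

If $Y\to X$ is a Galois \'etale cover, the stabilizer~$\Delta$ of~$T'$ is then an extension of a quotient of $\Pi=\prod_{\ell\ne p}\Z_\ell^r$ by a $p$-group~$P$. For every local system~$\cF$ of finite $\Z/n$-modules trivialized by~$Y$, with $n$ prime to~$p$ and with stalk~$\cF_0$, we have $H^*_\et(T,\cF)\simeq H^*(\Pi,\cF_0^P)$.
\end{thmintro}

Over a discretely valued field, we recover the form of the nearby cycles found by M.~Rapoport and Th.~Zink~\cite{RZ82} for semistable models and by C.~Nakayama~\cite{Nak98} for log smooth ones.

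\begin{corintro}\label{cor:nearby}
Let $X$ be a geometrically reduced equidimensional projective scheme over a complete discretely valued field. After a finite extension of the field, any projective flat model of~$X$ has an admissible blow-up with geometrically reduced special fibre on which, for all $n$ invertible in the residue field, the stalks of $R^1\Psi(\Z/n)$ are free and the cup product induces isomorphisms
\[\textstyle\bigwedge^qR^1\Psi(\Z/n)\xrightarrow{\ \sim\ }R^q\Psi(\Z/n),\qquad q\ge0.\]
\end{corintro}

For smooth curves, Theorem~\ref{thm:main} follows from the semistable reduction theorem, whose analytic proof~\cite{BL85} proceeds by simplifying formal fibres. See also~\cite{Wew05} for a cohomological point of view. For smooth varieties over a discretely valued field of residue characteristic~$0$, it follows from~\cite{KKMS73}. In positive residue characteristic, the usual substitute is A.~J.~de Jong's theorem~\cite{dJ96,dJ97}, which V.~Berkovich used in~\cite{Ber99} to prove that smooth spaces are locally contractible. However, the quotient of a Galois alteration by its group is only a model of a birational modification of~$X$. The main point of the theorems above is that $X$ itself is left unchanged. When $X$ is singular it has no semistable model at all, and we know of no earlier result of this kind in higher dimension, even in residue characteristic~$0$.

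The proof is an induction on the dimension. An alteration provides a satisfactory model of the blow-up of~$X$ along some ideal~$\cI$, with centre~$Z$ and exceptional divisor~$E$. The induction provides satisfactory models of $E$ and~$Z$. These three models are unrelated, but they can be made to act at different distances from~$Z$. To do so, we blow up an ideal of the form
\[\cI^{m+1}+\alpha\,\cI'+\alpha\beta\,\cJ,\qquad 1\gg|\alpha|\gg|\beta|>0,\]
which is a variant of the deformation to the normal cone. Each formal fibre of the result is then controlled by one of the three models. The singularities created in this way are far from semistable, but they are conical and do not affect homotopy types.

The paper is organized as follows. The first section introduces a notion of equivalence that handles the topological and \'etale invariants together. In the second, we run de Jong's method in a form that applies to affinoid spaces and keeps track of the ideal being blown up. The third describes thin neighbourhoods of a closed subspace inside all the formal fibres at once. It is a local and uniform version of the tubular neighbourhood theorems of~\cite{Hub98,Ito20}, and is close in spirit to the constancy results for sublevel sets in~\cite{Poi14,HL16}. The model is constructed in the last section.

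We use the following conventions. Analytic spaces are Hausdorff, countable at infinity, finite-dimensional and taken with their reduced structure. Toric varieties are normal, and $\T$ denotes their dense torus. The closed unit disc is~$\D$, and $n$ is always a positive integer prime to~$p$. Ideals on models are finitely generated, and they are \emph{open} if they contain a non-zero constant. We write $\cX_\cI$ for the blow-up of~$\cI$, $|\cI|$ for the maximum of the absolute values of local generators, and $\tube{S}$ for the preimage of a set~$S$ under the reduction map. We use GAGA over affinoid algebras freely, and refer to~\cite{FK18} for the finiteness and flatness properties of schemes over~$R_d$. Finally, recall from~\cite[I, 5.1.4]{RG71} that for any ideal~$\cJ$ on~$\cX_\cI$ there are an ideal $\cI'\subset\cI$ and an integer $m\ge1$ such that
\begin{equation}\label{eq:compose}
\cX_{\cI'}=(\cX_\cI)_\cJ\quad\text{and}\quad\cI'=\cI^m\cJ\ \text{ on }\cX_\cI.
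\end{equation}

\section{Equivalences}

We attach three kinds of invariants to an analytic space~$S$: the groups $H^*_\et(S,\F_\ell)$ for $\ell\ne p$, the sheaf cohomology $H^*(|S|,\Z)$, and the groupoids of torsors on~$|S|$ under discrete groups. A \emph{tame cover} is a finite composite of \'etale torsors under finite abelian groups of order prime to~$p$.

\begin{defi}
A morphism $S'\to S$ is a \emph{weak equivalence} if it preserves these invariants. It is an \emph{equivalence} if its pull-back to every tame cover of~$S$ is a weak equivalence.
\end{defi}

We shall use the following formal properties.

\begin{enumerate}[(E1)]
\item An equivalence induces a bijection on isomorphism classes of abelian torsors of order prime to~$p$. Hence every tame cover of its source comes from its target, and equivalences satisfy the two-out-of-three rule.
\item The three invariants satisfy Mayer--Vietoris descent for a union of two closed analytic domains (see \cite[\S3]{Ber94} for the \'etale case). By proper base change, they also satisfy descent for an abstract blow-up square, given by a projective morphism that is finite, radicial and surjective outside a Zariski closed subset. These squares are stable under pull-back, so equivalences can be checked on their pieces.
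\item Suppose that the fibres of a compact morphism are subsets of the affine line that become closed discs over an algebraic closure. Then it is an equivalence. Indeed, the fibres are contractible, and one applies topological proper base change and \cite[5.3.1]{Ber93}.
\item Let $i\colon S'\to S$ be a closed immersion and $h\colon\D\times S\to S$ a morphism such that $h_1$ is the identity and $h_0$ is a retraction onto~$S'$. Then $i$ is an equivalence. Indeed, $h_0\colon S\to S$ is one by (E1) and~(E3), and $i$ is a retract of~$h_0$ over~$S$.
\end{enumerate}

A \emph{quotient} by a finite group~$G$ is a finite surjective $G$-invariant morphism $S\to\bar S$ such that $G$ acts transitively on the geometric fibres. The next lemma is the classical argument of P.~A.~Smith and E.~E.~Floyd (\textit{cf.}~\cite[chapter~III]{Bre72}).

\begin{lem}\label{lem:smith}
Let $S\to\bar S$ and $S'\to\bar S'$ be quotients by~$G$. If a morphism $\bar S'\to\bar S$ lifts to a $G$-equivariant (weak) equivalence $S'\to S$, then it is a (weak) equivalence.
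\end{lem}
\begin{proof}
By pulling back to tame covers, we reduce to weak equivalences. Fix a prime~$\ell$, and let $H$ denote either topological cohomology or, if $\ell\ne p$, \'etale cohomology, with coefficients in~$\F_\ell$. Fixed loci are taken in the corresponding sense. Both cohomological dimensions are finite, by \cite[3.2.6]{Ber90} and \cite[4.2.6]{Ber93}.

Suppose first that $G$ has order~$\ell$. The equivariant cohomology groups of $S$ and~$S'$ agree. Since $G$ acts freely outside~$S^G$, we have $H^*_G(S,S^G)=H^*(\bar S,S^G)$, which vanishes in large degrees. Hence $H^q_G(S)=\bigoplus_iH^i(S^G)$ for large~$q$, and
\begin{equation}\label{eq:fixed}
H^*(S^G)\simeq H^*(S'^{\,G}).
\end{equation}
Two applications of the five lemma give $H^*(\bar S)\simeq H^*(\bar S')$. By induction, both conclusions hold for $\ell$-groups. For a general~$G$, the transfer makes $H^*(\bar S)$ a functorial direct summand of the cohomology of the quotient by a Sylow $\ell$-subgroup, so again $H^*(\bar S)\simeq H^*(\bar S')$. The transfer also shows that the relative integral cohomology of $|\bar S'|\to|\bar S|$ is killed by the order of~$G$. Every prime acts invertibly on it, so it vanishes.

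A torsor on~$|\bar S|$ is the same as an equivariant torsor on~$|S|$ such that every $\sigma\in G$ of prime power order acts trivially over~$|S|^\sigma$. Equivariant torsors on $|S|$ and~$|S'|$ correspond to each other. The set of points of $|S|^\sigma$ over which $\sigma$ acts trivially is open and closed. By~\eqref{eq:fixed} in degree~$0$, the condition can therefore be checked on~$|S'|^\sigma$.
\end{proof}

In particular, it suffices to test an equivalence on a cofinal family of Galois tame covers. We shall also consider, once, a compatible family of morphisms from a space to the members of a filtered tower of finite covers of another. The invariants of the tower are by definition the colimits of those of its members. Property~(E2) and Lemma~\ref{lem:smith} hold for weak equivalences of this kind, with the same proofs.

\begin{lem}\label{lem:convex}
Let $W$ be an analytic space and $\T$ a torus with character group~$M$. Let $L\subset W\times\T$ be an analytic domain defined by finitely many inequalities $|\chi|<\gamma$ or $|\chi|\le\gamma$, with $\chi\in M$ and $\gamma\colon W\to\R_{>0}$ continuous. Assume that the corresponding strict inequalities have a common solution over each point of~$W$. Then $L\to W\times\T$ is an equivalence. The topological invariants of~$L$ are those of~$W$, and
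\[H^*_\et(L,\F_\ell)=H^*_\et(W,\F_\ell)\otimes\textstyle\bigwedge^*M.\]
\end{lem}
\begin{proof}
Consider the proper map $\rho\colon W\times\T\to|W|\times\mathrm{Hom}(M,\R)$ given by the logarithms of the absolute values of the characters. Its fibres are products of circles $\{|t_i|=r_i\}$ over the completed residue fields of~$W$. They are contractible (\textit{cf.}~\cite[\S6.1]{Ber90}), and their geometric \'etale cohomology is the exterior algebra on the Kummer classes of the~$t_i$. Hence $R\rho_*\F_\ell$ is the pull-back of $R\nu_*\F_\ell\otimes\bigwedge^*M$, where $\nu\colon W_\et\to|W|$ is the natural morphism.

The set $\rho(L)$ has convex fibres over~$|W|$, and a partition of unity gives a continuous section. It is therefore fibrewise contractible. This computes the invariants of~$L$, and they do not depend on~$L$.

For connected~$W$, the formula in degree~$1$ shows by induction that the covers $W'\times\T\to W\times\T$, given by a tame cover of~$W$ and by $[n]$ on~$\T$, are cofinal among connected tame covers. The hypothesis on~$L$ is preserved by pull-back to them.
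\end{proof}

\begin{defi}
A family $f=(f_1,\dots,f_r)$ of invertible functions on a connected space~$S$ is a \emph{system of coordinates} if $f=\iota\circ\theta$, where $\theta$ is an equivalence from~$S$ to a torus and $\iota$ is an isogeny onto~$\Gm^r$ of degree prime to~$p$.
\end{defi}

We call \emph{negligible} a function of the form $c(1+\eta)$, with $c\in K^*$ and $|\eta|<1$ everywhere.

\begin{lem}\label{lem:coord}
\begin{enumerate}[\rm(i)]
\item If $S$ admits an equivalence~$\theta$ to a torus, then every morphism~$\theta'$ from~$S$ to a torus that is an isomorphism on $H^1_\et(-,\F_\ell)$ for all $\ell\ne p$ is an equivalence.
\item A system of coordinates remains one when its members are raised to non-zero powers or multiplied by negligible functions. If $S'\to S$ is an equivalence, a family on~$S$ is a system of coordinates if and only if its pull-back to~$S'$ is.
\item Let $S\to\bar S$ be a quotient by~$G$, with $S$ connected. A family on~$\bar S$ whose pull-back to~$S$ is a system of coordinates is itself one.
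\end{enumerate}
\end{lem}
\begin{proof}
(i) The covers $S[\theta^{1/n}]$ and $S[\theta'^{\,1/n}]$ coincide, since both are the maximal abelian cover of exponent~$n$. This cover has the invariants of a torus, and its first cohomology group with $\Z_\ell$ coefficients is $\frac1nH^1_\et(S,\Z_\ell)$. So $\theta'^{\,1/n}$ is a weak equivalence.

(ii) Negligible functions have trivial Kummer classes and isogenies of $p$-power degree are equivalences, so the first assertion follows from~(i). The second follows from~(E1).

(iii) For $g\in G$, the ratio $g^*\theta/\theta$ is a constant $\kappa(g)\in\ker\iota$. Thus $\theta$ is equivariant when $G$ acts on the torus through translations by~$\kappa$. It descends to a morphism from~$\bar S$ to the quotient of the torus by~$\kappa(G)$, because this quotient is \'etale over~$\Gm^r$. Lemma~\ref{lem:smith} applies.
\end{proof}

The induction will require some control of closed subspaces. A \emph{lattice} on a space~$Y$ is a finite family~$\cZ$ of Zariski closed subsets that contains $\emptyset$ and~$Y$ and is stable under unions and intersections. Let $\Omega$ be a connected open subset of~$Y$. Consider a morphism from~$\Omega$ to an affine toric variety~$U$ such that the zero locus in~$\Omega$ of every regular character is the trace of a member of~$\cZ$. The pull-back of $[n]\colon U\to U$ along such a morphism is called a \emph{Kummer cover} of~$\Omega$.

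\begin{defi}
The set~$\Omega$ is \emph{conical} if, for every $Z\in\cZ$ that meets it, the inclusion $\Omega\cap Z\to\Omega$ is an equivalence and remains one after pull-back to any Kummer cover.
\end{defi}

\begin{lem}\label{lem:link}
Let $\Omega$ be conical. Suppose that it is isomorphic to an open subset of an affine toric variety~$U$, in such a way that the trace of every orbit closure is the trace of a member of~$\cZ$. Then one of the orbits that meet~$\Omega$, say~$O$, lies in the closure of all the others.

Let $t_1,\dots,t_s$ be characters forming a basis of the character group modulo the characters that are invertible along~$O$. If $\theta\colon\Omega\to\Gm^r$ is an equivalence, then so is $(\theta,t)\colon\Omega\cap\T\to\Gm^{r+s}$.
\end{lem}
\begin{proof}
If two distinct orbits were minimal among those that meet~$\Omega$, the union of their closures would have a disconnected trace. This proves the first assertion.

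Let $j\colon\Omega\cap\T\to\Omega$ be the inclusion. Near an orbit~$O'$, the variety~$U$ is the product of~$O'$ and a toric variety with a fixed point. Apply Lemma~\ref{lem:convex} to product neighbourhoods. It shows that $j$ preserves the topological invariants locally, hence globally. It also shows that $R^qj_*\F_\ell$ is constant on each orbit, and that the cup products of the classes of the~$t_i$ identify the restriction of $Rj_*\F_\ell$ to $\Omega\cap O$ with an exterior algebra.

Let $O'\ne O$ be an orbit that meets~$\Omega$. The traces of $\overline{O'}$ and of $\overline{O'}\setminus O'$ are both equivalent to~$\Omega$. So the extension by zero of a constant sheaf on $\Omega\cap O'$ has no cohomology. By d\'evissage,
\[H^*_\et(\Omega\cap\T,\F_\ell)=H^*_\et(\Omega\cap O,Rj_*\F_\ell)=H^*_\et(\Omega,\F_\ell)\otimes\textstyle\bigwedge^*(t_1,\dots,t_s).\]
Hence $(\theta,t)$ is a weak equivalence.

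Now let $\Omega_n$ be a connected component of the Kummer cover defined by $\Omega\to U\times\Gm^r$. It is \'etale over the source of $[n]\colon U\to U$, and it is equivalent to the preimage of any union of orbit closures that meets~$\Omega$. The preimage of $\Omega\cap O$ is obtained by extracting $n$-th roots of~$\theta$ and of some other invertible functions, so it equals $(\Omega\cap O)[\theta^{1/n}]$. Therefore $\theta^{1/n}$ is an equivalence on~$\Omega_n$. The previous argument shows that $(\theta^{1/n},t^{1/n})$ is a weak equivalence on the part of~$\Omega_n$ above~$\T$. This part is a Galois cover of the connected space $(\Omega\cap\T)[\theta^{1/n},t^{1/n}]$, and we conclude by Lemma~\ref{lem:smith}.
\end{proof}

\section{Toroidal alterations}

We begin with the standard description of units on polyhedral domains.

\begin{lem}\label{lem:unit}
Let $U$ be an affine toric variety, and let $B\subset U$ be a non-empty domain defined by finitely many inequalities $|\chi|<r$ or $|\chi|\le r$, with $\chi$ a regular character and $r>0$. Let $W$ be connected, and let $f$ be a function on $W\times B$ that is invertible on $W\times(B\cap\T)$. Then $f=a\chi(1+\eta)$, where $a$ is invertible on~$W$, $\chi$ is a regular character and $|\eta|<1$.
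\end{lem}
\begin{proof}
Expand $f=\sum a_\chi\chi$. Over each point of~$W$ and each point of the polyhedron that defines $B\cap\T$, one term strictly dominates the others. By connectedness, it is always the same term~$a\chi$. The characters that occur in $\eta=f/(a\chi)-1$ are bounded on the polyhedron, hence regular on~$U$. Finally, every point of~$B$ is dominated by a monomial point of $B\cap\T$, so $|\eta|<1$ everywhere.
\end{proof}

\begin{defi}
A \emph{toroidal model} is an integral model~$\cV$ with reduced special fibre, together with a Zariski closed subset~$D$ of its generic fibre~$V$ and an action of a finite group~$G$ preserving~$D$, such that the following hold.
\begin{enumerate}[\rm(T1)]
\item Every formal fibre is the product of an open polydisc and an open subset of an affine toric variety defined by finitely many inequalities $|\chi|<r$. Under this identification, $D$ is the toric boundary.
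\item There is a lattice on~$V$ whose traces on each formal fibre include the traces of all the orbit closures.
\item There are finitely many $G$-stable invertible ideals on~$\cV$, trivial on $V\setminus D$, such that on each formal fibre every character is, up to a negligible function, a monomial in their local generators.
\item Every point of~$V$ has a neighbourhood $W\times B$ in which it lies on $W\times\{0\}$. Here $W$ is affinoid, $B=\{\max_i|\chi_i|\le\delta\}$, and the $\chi_i$ are non-trivial characters generating the ring of an affine toric variety with a fixed point~$0$. Again, $D$ is the toric boundary.
\end{enumerate}
\end{defi}

A toroidal model is normal, since its generic fibre is normal and its special fibre is reduced. An open disc embeds in~$\Gm$, so each formal fibre is also an open subset of an affine toric variety, with $D$ as toric boundary.

\begin{lem}\label{lem:curve}
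Let $\cV_1$ be a toroidal model. Let $\cC\to\cV_1$ be a projective nodal curve with geometrically connected fibres, smooth over $V_1\setminus D_1$, with disjoint sections in its smooth locus. Let a finite group~$G$ act on~$\cC$, compatibly with a homomorphism to the group of~$\cV_1$, and permuting the sections. Assume that each node has \'etale locally an equation $uv=g^2$, with $g$ a function on the base.

Then the ideals $(u,v,g)$ glue to an ideal~$\cN$, and $\cV=\cC_\cN$ is toroidal. Its boundary is the union of the sections and of the preimage of~$D_1$.
\end{lem}
\begin{proof}
The ideals $(u,v)$ and $(g^2)$ are intrinsic, and $(g^2)$ determines $(g)$ because the base is normal. So $\cN$ is well defined and $G$-stable. The blow-up is covered by the charts $u\cdot(g/u)=g$ and $v\cdot(g/v)=g$. Hence $\cV\to\cV_1$ is again a nodal curve. After renaming, each of its nodes has an equation $uv=g$ in which $u$ generates~$\cN$. In particular, the two branches cannot be conjugate.

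An \'etale morphism induces isomorphisms on formal fibres \cite[4.4]{Ber99}. Let $T$ be a formal fibre of~$\cV$ over a formal fibre~$T_1$ of~$\cV_1$. At a smooth point, $T$ is the product of~$T_1$ and an open disc. If the point is marked, we take an equation of the section as the coordinate of the disc and count it as a new character. At a node, $T=\{uv=g,\ |u|<1,\ |v|<1\}$. By Lemma~\ref{lem:unit}, $g$ is a character~$\chi$ times a negligible function, which we absorb into~$v$. The equation $uv=\chi$ defines a normal toric variety, whose character group is obtained by adjoining~$u$. This proves~(T1). It also proves~(T3), using $\cN$, the ideal of the union of the sections, and the ideals coming from~$\cV_1$.

An orbit in~$T$ is determined by its image in~$T_1$ and by whether it lies in the union of the sections, in the zero locus of~$\cN$ and in the set of nodes. Thus the orbits are traces of members of a fixed finite family of constructible sets. Taking closures gives~(T2).

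For~(T4), recall that the \'etale germs over a pointed space correspond to the finite separable extensions of the completed residue field \cite[3.4.1]{Ber93}. So an \'etale germ over $W\times B$ at a point of $W\times\{0\}$ is again of the form $W'\times B$. At an unmarked smooth point, $V$ is \'etale over $V_1\times\mathbf A^1$. At a marked point, it is locally isomorphic to $V_1\times\mathbf A^1$, with the section as zero section. At a node, the branches are rational, so $V$ is locally $\{uv=g\}$ over an \'etale germ over~$V_1$, and we apply Lemma~\ref{lem:unit} to~$g$.
\end{proof}

The next proof follows de Jong's fibration method~\cite{dJ96,dJ97}, in the version using stable maps that is pointed out in~\cite{AO01}. The variables of the polydisc are made algebraic one at a time, by a classical Weierstrass argument.

\begin{prop}\label{prop:base}
Let $\cB=\P^b_{R_a}$, with affine coordinates $s_1,\dots,s_b$. Let $F$ be a finite extension of its function field $K(\cB)$, let $x\in\P^N(F)$, and let $f\in R_a[s_1,\dots,s_b]$ be non-zero. There is a toroidal model~$\cV$, projective over~$\cB$, such that:
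\begin{enumerate}[\rm(i)]
\item its function field~$F'$ is a finite normal extension of $K(\cB)$ containing~$F$, and $G=\mathrm{Aut}(F'/K(\cB))$;
\item $x$ extends to a morphism $\cV\to\P^N$;
\item $\cV_K\setminus D$ is the normalization in~$F'$ of $\Spec(R_a\otimes K)[s,1/f']$, for some non-zero multiple~$f'$ of~$f$.
\end{enumerate}
\end{prop}
\begin{proof}
By Segre embeddings, $x$ may stand for finitely many points, and we include $[1:s_1:\dots:s_b]$ among them. The case $a=b=0$ is trivial.

\smallskip
\emph{From $(a,b-1)$ to $(a,b)$.} Let $F_0$ be the function field of $\P^{b-1}_{R_a}$. After enlarging~$F$, we may assume that it is normal over $F_0(s_b)$ and that it is the function field of a smooth projective geometrically connected curve~$C$ over a finite normal extension~$F_1$ of~$F_0$. We may also assume that the points of~$C$ where $s_b=\infty$ or $f=0$ are rational, and we mark them. Include an embedding of~$C$ in~$x$, and replace $x$ by the product of its conjugates. Then $x$ is a stable map from the marked curve~$C$.

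The stack of stable maps of this type over~$\Z$ is proper, has finite diagonal and has a projective coarse space \cite[\S2]{AO01}. By \cite[2.7]{EHKV01}, it receives a finite surjection from a projective scheme~$H$. After enlarging~$F_1$, our stable map comes from a point of $H(F_1)$. The nodes of the universal curve over~$H$ are covered by finitely many charts $uv=g_i$, where $g_i$ is a function on a scheme~$H_i$ that is \'etale and of finite type over~$H$. Enlarge $F_1$ again so that each $H_i\times_H\Spec F_1$ consists of rational points at which $g_i$ is a square.

Choose a non-zero $f_0\in R_a[s_1,\dots,s_{b-1}]$ with the following property. Over the normalization in~$F_1$ of the open subset $\{f_0\ne0\}$ of the generic fibre, the stable map spreads out to a smooth curve, finite over~$\P^1$ via~$s_b$, whose markings form the locus where $s_b=\infty$ or $f=0$.

Apply the induction hypothesis to~$F_1$, the point of~$H$ and~$f_0$. We get a toroidal model~$\cV_1$ carrying a family of stable maps~$\cC$. Let $F'$ be the function field of~$\cC$. An automorphism of~$F'$ over $F_0(s_b)$ acts on~$\cV_1$. It preserves the generic stable map, up to permuting the markings and the factors of the target. It extends to~$\cC$, because the stack has finite diagonal and $\cV_1$ is normal. Each $g_i$ is a square on the normal scheme $H_i\times_H\cV_1$. Lemma~\ref{lem:curve} now gives the required model.

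\smallskip
\emph{From $(a-1,1)$ to $(a,0)$.} Let $\cK\subset R_a$ be the ideal generated by the coefficients of the norm of the linear form $\sum x_iy_i$, after clearing denominators. By a theorem of Kronecker, the product of the conjugates of the fractional ideal $(x_0,\dots,x_N)$ is integral over the ideal of coefficients of this norm. On a normal model, with function field as in~(i), on which $\cK$ is invertible, the two ideals are therefore equal, and $x$ extends.

The field~$F$ is contained in the extension of $\Frac R_a$ generated by some $p$-power roots of the~$t_i$ and by a root of a monic polynomial $Q\in R_a[y]$ with discriminant $\mathfrak d\ne0$. After an automorphism of~$R_a$, we may assume that $\mathfrak d$, $f$ and some non-zero element of~$\cK$ are each the product of a constant, a unit and a Weierstrass polynomial in~$t_a$. Modulo an element of this form, every element of~$R_a$ is congruent to an element of $R_{a-1}[t_a]$. So $\cK$ has generators in $R_{a-1}[t_a]$. Likewise, for a fixed $\varpi\in K$ with $0<|\varpi|<1$, there is a monic polynomial $Q_1\equiv Q\pmod{\varpi\mathfrak d^2}$ with coefficients in $R_{a-1}[t_a]$. By Newton's method, $Q$ has a root in $R_a[y]/(Q_1)$. Hence $F$ embeds in a compositum of $\Frac R_a$ with a finite extension~$F^\flat$ of $\Frac R_{a-1}[t_a]$.

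Apply the case $(a-1,1)$ to~$F^\flat$, the point defined by the generators of~$\cK$, and the Weierstrass polynomial of~$f$. Base change the resulting model along the flat morphism $\Spec R_a\to\P^1_{R_{a-1}}$. On formal completions, this amounts to passing to an open formal subscheme, so (T1)--(T4) are preserved. We take a connected component and its stabilizer.
\end{proof}

\begin{cor}\label{cor:alteration}
Let $\cX$ be a model and $X_1$ an irreducible component of~$X$. Let $F$ be a finite extension of the function field $K(X_1)$, and let $Z_0\subset X$ be a Zariski closed subset that does not contain~$X_1$. There exist an ideal~$\cI$ on~$\cX$, a toroidal model~$\cV$ and a finite $G$-invariant morphism $\cV\to\cX_\cI$ such that:
\begin{enumerate}[\rm(i)]
\item the zero locus $Z\subset X$ of~$\cI$ contains $Z_0$ and the other components, but not~$X_1$;
\item $D$ is the preimage of~$Z$;
\item the function field of~$\cV$ is a normal extension of $K(X_1)$ containing~$F$, with automorphism group~$G$.
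\end{enumerate}
\end{cor}
\begin{proof}
By Noether normalization, the closure of~$X_1$ in~$\cX$ is projective and dominant over some~$R_a$. It has a generically finite dominant rational map to some $\cB=\P^b_{R_a}$. Choose an ideal~$\cI_0$ satisfying~(i) whose blow-up resolves this map. Apply Proposition~\ref{prop:base}, taking for~$x$ the generic point of~$\cX_{\cI_0}$ in a projective embedding, and for~$f$ a polynomial that vanishes on the image of the exceptional divisor. We get morphisms $\cV\to\cX_{\cI_0}\to\cB$.

Embed $\cV$ in a projective space over~$R_a$ by $[x_0:\dots:x_N]$. The coefficients of the norm of $\sum x_iy_i$ down to $K(\cB)$ define a rational map from~$\cB$ to a projective space. Multiplication of linear forms is a finite morphism, so $\cV$ is finite over the closure of the graph of this rational map. That closure is the blow-up of an ideal generated by homogeneous polynomials, which we may choose without common factor over the factorial ring $R_a\otimes K$. The zero locus of this ideal in~$\cB_K$ is then the indeterminacy locus.

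Over the normal open set in Proposition~\ref{prop:base}~(iii), the graph is finite and birational, so the rational map is defined there. Multiply the ideal by the ideals of the hyperplane at infinity and of the hypersurface $f'=0$. We obtain an ideal~$\cI_\cB$ such that $\cV$ is finite over its blow-up and $D$ is exactly the preimage of its zero locus. It remains to apply~\eqref{eq:compose} to $\cI_0$ and the pull-back of~$\cI_\cB$, and to replace $G$ by the subgroup that fixes $K(X_1)$.
\end{proof}

\section{Thin neighbourhoods}

Fix a model~$\cX$. A \emph{gauge} is a function $|\cI|/|\cJ|$ on~$X$, where $\cI$ and~$\cJ$ are ideals on~$\cX$ and $\cJ$ is open. Given a projective morphism $Y\to X$, we call \emph{tube} the preimage in~$Y$ of a formal fibre of~$\cX$. In this section, it is essential that the constants do not depend on the tube.

Suppose first that $Y=V$ is the generic fibre of a toroidal model. Fix finitely many gauges whose ideals~$\cI$ become invertible on~$V$ and trivial on $V\setminus D$. A \emph{box} is a compact analytic domain $W\times B$ of~$V$, with $W$ connected and $B$ as in~(T4), such that:
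\begin{itemize}
\item every tube~$T$ meets it in a product $T_W\times B$;
\item each of the gauges has the form $\gamma(w)\,|\chi|$ on it, with $\gamma$ continuous and positive and $\chi$ a regular character.
\end{itemize}

\begin{lem}\label{lem:boxes}
The space~$V$ belongs to the smallest class of compact analytic domains that contains the empty set and the boxes, and that contains $Q_1\cup Q_2$ whenever it contains $Q_1$, $Q_2$ and $Q_1\cap Q_2$.
\end{lem}
\begin{proof}
We show by induction on~$s$ that the class contains every compact analytic domain~$Q$ all of whose points have a chart~(T4) with $\dim B\le s$. By compactness, and by induction on the size of a finite cover, we may assume that $Q$ lies in the interior of one such chart $W\times B$. We may also assume that it lies over an affine open subset of~$\cX$, and that the ideals~$\cI$ are principal on~$Q$.

Let $B_\delta=\{\max_i|\chi_i|\le\delta\}$. For any analytic function~$h$, the difference $h(w,x)-h(w,0)$ tends to~$0$ uniformly for $x\in B_\delta$ as $\delta\to0$. Since $Q$ is a finite union of rational domains, $Q\cap(W\times B_\delta)$ is a product $W'\times B_\delta$ for small~$\delta$. Apply the same estimate to generators of the ring of the affine open subset and to generators of the ideals~$\cJ$, and apply Lemma~\ref{lem:unit} to generators of the ideals~$\cI$. We see that $W'\times B_\delta$ is a finite disjoint union of boxes for small~$\delta$.

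The points of $Q'=Q\cap\{\max_i|\chi_i|\ge\delta\}$ have charts of smaller dimension. So the induction hypothesis applies to~$Q'$ and to its intersection with $W'\times B_\delta$.
\end{proof}

By~(E2), a statement asserting that certain inclusions are equivalences for small values of some constants need only be proved on each box.

\begin{prop}\label{prop:core}
Let $Y\to X$ be any projective morphism, $\cZ$ a lattice on~$Y$ and $\psi$ a gauge. The following holds for all small enough $\eps>0$. For every tube~$T$ and every connected component~$\Omega$ of $T\cap\{\psi<\eps\}$, the inclusion $\Omega\cap\{\psi=0\}\to\Omega$ is an equivalence, and it remains one after pull-back to any Kummer cover of~$\Omega$.
\end{prop}
\begin{proof}
We use induction on the dimension of~$Y$ and on the number of its components of maximal dimension. Let $Y_1$ be such a component. If $\psi$ vanishes on~$Y_1$, we conclude by~(E2). Otherwise, apply Corollary~\ref{cor:alteration} to a model of the blow-up of~$Y_1$ along the ideal~$\cI$ of~$\psi$. We may arrange that $D$ contains the zero locus of~$\psi$ and the preimages of the members of~$\cZ$ that do not contain~$Y_1$. The morphism $V/G\to Y$ is part of an abstract blow-up square whose two other corners are covered by the induction hypothesis. By~(E2) and Lemma~\ref{lem:smith}, it suffices to treat~$V$. By Lemma~\ref{lem:boxes}, it suffices to treat a box.

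On a box, $\psi=\gamma|\chi|$. If $\chi=1$, the sets in question are empty for small~$\eps$. Otherwise, choose a cocharacter in the interior of the cone of~$B$. It gives an action $(\lambda,x)\mapsto\lambda\cdot x$ of the monoid~$\D$ on~$B$. This action preserves both $\Omega$ and $\Omega\cap\{\psi=0\}$, and retracts them onto $\Omega_0=\Omega\cap(W\times\{0\})$.

Let a Kummer cover of order~$n$ be given by $f\colon\Omega\to U$. For a regular character~$\mu$ of~$U$, the function $f^*\mu$ is either zero or invertible outside~$D$. In the second case it is a character times a unit. Indeed, this holds near~$\Omega_0$ by Lemma~\ref{lem:unit}, and every irreducible component of $\Omega\cap D$ meets~$\Omega_0$. A unit on~$\D$ is negligible, so
\[f^*\mu(\lambda^n\cdot x)=\tau_\mu(\lambda,x)^n\,f^*\mu(x),\qquad\tau_\mu=\lambda^{d_\mu}(1+\eta_\mu),\quad|\eta_\mu|<1.\]
Set $\tau_\mu=0$ in the first case. Then $\tau_\mu$ is multiplicative in~$\mu$. Multiplying the $n$-th root of $f^*\mu$ by~$\tau_\mu$ lifts the homotopy $(\lambda,x)\mapsto\lambda^n\cdot x$ to the cover. The lift retracts the preimages of $\Omega$ and of $\Omega\cap\{\psi=0\}$ onto that of~$\Omega_0$. We conclude by~(E4).
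\end{proof}

\begin{prop}\label{prop:collar}
Let $V\to X$ be a projective morphism from the generic fibre of a toroidal model. Let $\psi$ and~$\varphi$ be gauges whose ideals~$\cI$ are invertible on~$V$ with zero locus exactly~$D$. Take $\eps$ small enough, then $\eps'$ small enough, then $\eps''$ small enough. For every tube~$T$, setting $L=T\cap\{0<\psi<\eps\}$, the following hold.
\begin{enumerate}[\rm(i)]
\item The inclusions $T\cap\{\psi>\eps'\}\to T\setminus D$ and $T\cap\{\psi<\eps',\ \varphi>\eps''\}\to L$ are equivalences.
\item Let $u$ be a function on~$T$ with $|u|=\psi$ or $|u|=\varphi$, and let $c\in K$ with $0<|c|\le\eps'$. Then $S=T\cap\{|u-c|<|c|\}$ is contained in~$L$. A compatible choice of roots of~$c$ lifts it to the covers $L[u^{1/n}]$. For every tame cover $L'\to L$, the resulting map
\[S\times_LL'\longrightarrow\bigl(L'[u^{1/n}]\bigr)_n\]
is a weak equivalence.
\end{enumerate}
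\end{prop}
\begin{proof}
We may work on a box. If $B$ is a point, the gauges are bounded below and the assertions are trivial. Otherwise, both gauges have the form $\gamma|\chi|$ with $\chi$ vanishing at~$0$, and $\gamma$ is bounded above and below on~$W$. Along a ray in the interior of the cone of~$B$, they tend to~$0$ uniformly on~$W$. So all the sets in~(i) satisfy the hypothesis of Lemma~\ref{lem:convex}, and they are equivalent to $T_W\times\T$. This proves~(i).

For~(ii), we may assume that $T_W$ is connected. By Lemma~\ref{lem:unit}, there are coordinates $t_1,\dots,t_s$ on~$\T$ and an integer $d>0$ such that $u=a\,t_1^d(1+\eta)$, and we may drop the last factor. Apply Lemma~\ref{lem:convex} to~$L$, and also to~$S$ over the base $\{|at_1^d-c|<|c|\}\subset T_W\times\Gm$. This allows us to replace $L$ by $T_W\times\T$.

By Lemma~\ref{lem:smith}, it suffices to consider a cofinal family of covers~$L'$. We may therefore assume that $L'=W'\times\T$ and that $u=u_1^e$ on it, with $e$ prime to~$p$, $u_1=a_1t_1^q$ and $q$ a power of~$p$. The source splits into $e$ pieces, and so do the covers $L'[u^{1/n}]$ for $n$ divisible by~$e$. The pieces correspond bijectively. We are reduced to the case $L'=L$ and $u=at_1^q$.

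In this case $S=W_1\times\Gm^{s-1}$, with $W_1=\{|at_1^q-c|<|c|\}$. For $\rho<1$ close to~$1$, the geometric fibres of $\{|at_1^q-c|\le\rho|c|\}$ over~$T_W$ are closed discs. By~(E3) and a passage to the limit, $W_1\to T_W$ is an equivalence. On the other hand, $q$ is prime to~$n$, so the cover $y^n=at_1^q$ is again the product of~$T_W$ and a torus. Its topological invariants are those of~$T_W$, and its \'etale cohomology is $H^*_\et(T_W,\F_\ell)\otimes\bigwedge^*(y,t_2,\dots,t_s)$. The class of~$y$ dies in the tower, and the colimit is the cohomology of~$S$.
\end{proof}

\section{Construction of the model}

A \emph{local unit} on a model is a pair $(\cU,f)$, where $\cU$ is an open subset of the special fibre and $f$ is an invertible analytic function on~$\tube{\cU}$.

\begin{defi}
Let $\cX$ be a model, $Y\to X$ a finite morphism and $\cZ$ a lattice on~$Y$. We say that $\cX$ is \emph{adapted} to $(Y,\cZ)$ if there is a finite set of local units with the following property. For every closed point~$z$ of the special fibre, each connected component of the preimage of $\tube{z}$ in~$Y$ is conical and has a system of coordinates made of monomials in the local units defined at~$z$.
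\end{defi}

\begin{thm}\label{thm:adapted}
For all $\cX$, $Y$ and~$\cZ$, some admissible blow-up of~$\cX$ is adapted to $(Y,\cZ)$.
\end{thm}
\begin{proof}
We use induction on the dimension of~$X$ and on the number of its components of maximal dimension. The case of dimension~$0$ is trivial.

\smallskip
\emph{Step 1: three models.} Let $X_1$ be a component of maximal dimension. Apply Corollary~\ref{cor:alteration}, with $F$ containing the function fields of the components of~$Y$ that dominate~$X_1$. We get $\cI$, $Z$ and a finite morphism $\cV\to\cX_\cI$. Choosing $Z_0$ large enough, we may assume the following over $X\setminus Z$: the spaces $X$ and~$Y$ are normal, each component of~$Y$ dominates~$X_1$, and each member of~$\cZ$ is a union of connected components. Each of these components is then a quotient of $V\setminus D$ by a subgroup of~$G$.

Apply the induction hypothesis to the closure of~$Z$ in~$\cX$, and lift the resulting ideal. We get an open ideal~$\cJ$ on~$\cX$ such that the closure of~$Z$ in~$\cX_\cJ$ is adapted to $Y\times_XZ$ and the lattice induced by~$\cZ$.

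Let $E$ be the exceptional divisor in the generic fibre of~$\cX_\cI$. The morphism $D\to E$ is finite. Apply the induction hypothesis to the closure of~$E$ in~$\cX_{\cI\cJ}$. We get an open ideal~$\cJ'$ on~$\cX_\cI$ such that $(\cX_\cI)_{\cJ'}$ dominates~$\cX_\cJ$, and such that the closure of~$E$ in it is adapted to~$D$ and the lattice induced by~(T2). By~\eqref{eq:compose}, we have $(\cX_\cI)_{\cJ'}=\cX_{\cI'}$ with $\cI'=\cI^m\cJ'$ on~$\cX_\cI$.

\smallskip
\emph{Step 2: the blow-up.} Consider the gauges
\[\psi=|\cI|/|\cJ'|\qquad\text{and}\qquad\varphi=|\cI'|/|\cJ|.\]
The first is a gauge for $\cX_\cI$ and~$\cX_{\cI'}$, and the second for $\cX_{\cI'}$ and~$\cX_\cJ$. Choose $\eps>0$ small enough, then $\alpha\in K^*$ small enough, then $\beta\in K^*$ small enough. Only finitely many conditions are imposed below, each in this order. In particular, $\varphi\le|\beta|$ implies $\psi<|\alpha|$. Set
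\[\cA=\cI^{m+1}+\alpha\,\cI'+\alpha\beta\,\cJ.\]
This is an open ideal on~$\cX$. We shall prove that $\cX_\cA$ is adapted.

Locally on~$\cX$, the reduction of a point in~$\cX_\cA$ is given by its reduction in~$\cX$ and by the reduction of the projective point whose coordinates are generators of the three summands. The ratios of the absolute values of consecutive summands are $\psi/|\alpha|$ and $\varphi/|\beta|$. So either one summand dominates, or two consecutive ones do. Accordingly, each formal fibre of~$\cX_\cA$ has one of the following forms:
\begin{enumerate}[(a)]
\item $\tube{z}\cap\{\psi>|\alpha|\}$, with $z\in\cX_\cI$;
\item $\tube{z}\cap\{\psi<|\alpha|,\ \varphi>|\beta|\}$, with $z\in\cX_{\cI'}$;
\item $\tube{z}\cap\{|u-c|<|c|\}$, with $z\in\cX_{\cI'}$, where $u$ is the ratio of local generators at~$z$ either of $\cI$ and~$\cJ'$, in which case $|c|=|\alpha|$, or of $\cI'$ and~$\cJ$, in which case $|c|=|\beta|$;
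\item $\tube{z}\cap\{\varphi<|\beta|\}$, with $z\in\cX_\cJ$.
\end{enumerate}
The first three avoid~$E$, and we view them as subsets of $X\setminus Z$.

\smallskip
\emph{Step 3: the local units.} Let $\cU_0$, $\cU_1$ and~$\cU_2$ be the open subsets of~$\cX_\cA$ on which $\cA$ is generated by its first, second and third summand. They map to $\cX_\cI$, $\cX_{\cI'}$ and~$\cX_\cJ$ respectively. The points of type~(a) lie in~$\cU_0$, those of types (b) and~(c) in~$\cU_1$, and those of type~(d) in~$\cU_2$. The generic fibres of the completions of $\cU_0$ and~$\cU_1$ avoid~$Z$. We have $\psi\le|\alpha|$ on that of~$\cU_1$, and $\varphi\le|\beta|$ on that of~$\cU_2$.

After refining their domains, the local units on the closure of~$Z$ lift to functions on the generic fibres of affine open formal subschemes of~$\cX_\cJ$. By compactness, the lifts are invertible where $\varphi\le|\beta|$, so they define local units on~$\cU_2$. In the same way, the local units on the closure of~$E$ have lifts that are invertible where $\psi<\eps$, and these define local units on~$\cU_1$.

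Since $\cV\to\cX_\cI$ is finite, each ideal in~(T3) is principal above the members of a finite affine cover of~$\cX_\cI$. The norms down to $K(X_1)$ of the generators are invertible outside~$Z$, so they define local units on $\cU_0\cup\cU_1$. The ideals are $G$-stable, so each norm is a positive power of the generator times a unit of~$\cV$. Therefore:
\begin{itemize}
\item[$(*)$] on each formal fibre of~$\cV$, every character has a positive power that is, up to a negligible function, a monomial in our local units.
\end{itemize}

\smallskip
\emph{Step 4: type~{\rm(d)}.} Let $\Omega$ be a connected component of the preimage in~$Y$, and let $\Omega_Z$ be its part above~$Z$. By Proposition~\ref{prop:core}, $\Omega_Z\to\Omega$ is an equivalence. So $\Omega_Z$ is a connected component of the preimage of a formal fibre of the closure of~$Z$ in~$\cX_\cJ$. By Lemma~\ref{lem:coord}, the lifts of its coordinates are coordinates on~$\Omega$. Apply Proposition~\ref{prop:core} also to each member of~$\cZ$. Since $\Omega_Z$ is conical, (E1) shows that $\Omega$ is conical.

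\smallskip
For the remaining types, a connected component of the preimage in~$Y$ is contained in every member of~$\cZ$ that it meets, so it is conical. It is a quotient of a connected component of the preimage in~$V$. By Lemma~\ref{lem:coord}~(iii), it suffices to find coordinates of the required form on the components of the preimage in~$V$.

\smallskip
\emph{Step 5: type~{\rm(a)}.} The preimage of $\tube{z}$ in~$V$ is a disjoint union of formal fibres~$T$ of~$\cV$. By Proposition~\ref{prop:collar}~(i), $T\cap\{\psi>|\alpha|\}$ is equivalent to $T\setminus D$. By (T1), (E4) and Lemma~\ref{lem:convex}, a basis of characters is a system of coordinates on $T\setminus D$. We conclude by~$(*)$ and Lemma~\ref{lem:coord}~(ii).

\smallskip
\emph{Step 6: type~{\rm(b)}.} Let $z\in\cX_{\cI'}$, and let $\Omega$ be a connected component of the preimage in~$V$ of $\tube{z}\cap\{\psi<\eps\}$. The argument of Step~4, with $D\to E$ in place of $Y\times_XZ\to Z$, shows that $\Omega$ is conical for the lattice of~(T2). It also shows that $\Omega$ has coordinates $f=\iota\circ\theta$ that are monomials in the lifted local units.

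The set~$\Omega$ lies in a formal fibre of~$\cV$, hence in an affine toric variety. By Lemma~\ref{lem:link}, there are characters $t_1,\dots,t_s$ such that
\[(\theta,t_1,\dots,t_s)\colon L=\Omega\setminus D\longrightarrow\Gm^{r+s}\]
is an equivalence. Hence $(f,t_1,\dots,t_s)$ is a system of coordinates on~$L$. By~$(*)$, we may replace the~$t_i$ by monomials in our local units. By Proposition~\ref{prop:collar}~(i), the same functions are coordinates on $L\cap\{\psi<|\alpha|,\ \varphi>|\beta|\}$.

\smallskip
\emph{Step 7: type~{\rm(c)}.} Keep the notation of Step~6, and set $S=L\cap\{|u-c|<|c|\}$. On~$\Omega$, the function~$u$ is a unit times a positive power of a generator of~$\cI$. By Lemma~\ref{lem:unit}, it is a unit times a character. This character vanishes on the smallest orbit that meets~$\Omega$, because $\Omega$ meets~$D$. So we may choose the~$t_i$ in such a way that
\[u=v\,t_1^{\,eq},\]
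where $v$ is invertible on~$\Omega$, $e$ is prime to~$p$ and $q$ is a power of~$p$.

On $\Omega'=\Omega[\theta^{1/e}]$, the unit~$v$ has an $e$-th root~$v_1$. Let $L'$ and~$S'$ be the preimages of $L$ and~$S$ in~$\Omega'$, and put $u_1=v_1t_1^q$, so that $u=u_1^e$. The Kummer class of~$v_1$ is a combination of those of~$\theta^{1/e}$. By Lemma~\ref{lem:coord}~(i),
\[(u_1,\theta^{1/e},t_2,\dots,t_s)\colon L'\longrightarrow\Gm\times\Gm^{r+s-1}\]
is an equivalence. For $n$ divisible by~$e$, the cover $L'[u^{1/n}]$ therefore has $e$ connected components, each equivalent to the cover of this torus obtained by extracting a root of the first coordinate. In the colimit, each component has the invariants of $\Gm^{r+s-1}$. The same holds after pull-back along any tame cover of $\Gm^{r+s-1}$.

By Proposition~\ref{prop:collar}~(ii), the morphism $(\theta^{1/e},t_2,\dots,t_s)$ is then an equivalence on each connected component of~$S'$. Each component of~$S$ is a quotient of one of these. By Lemma~\ref{lem:coord}~(iii), it has $(f,t_2,\dots,t_s)$ as a system of coordinates, and we conclude by~$(*)$.
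\end{proof}

We can now deduce the results announced in the introduction.

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:cover}]
Apply Theorem~\ref{thm:adapted} to $X\sqcup Y\to X$. Every connected component~$T'$ of a formal fibre, or of its preimage in~$Y$, then admits an equivalence to a torus. Since tori are contractible, this gives~(ii) and the first part of~(i). If $\cX$ is projective over~$K^\circ$, then $T'$ is a connected component of a semi-algebraic subset of a projective variety. By \cite[14.2.1]{HL16}, it has the homotopy type of a finite simplicial complex. It is acyclic and simply connected, hence contractible.

By the finiteness theorem of Grauert and Remmert \cite[\S6.4]{BGR84}, the sheaf of power-bounded functions is finite over the structure sheaf of the completed model. A suitable constant multiple of it is an open ideal. Blowing up this ideal replaces the model by its integral closure in the generic fibre, which has reduced special fibre. Since $X$ is equidimensional, the new formal fibres are connected, by Bosch's theorem (\cite[Satz~6.1]{Bos77}; see also \cite[\S2]{Poi14}). They are thus the connected components of the old ones. This proves Theorem~\ref{thm:main} and the first part of Theorem~\ref{thm:cover}.

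Suppose that $Y\to X$ is a Galois \'etale cover. The coordinates of~$T'$ are invariant under~$\Delta$. As in Lemma~\ref{lem:coord}~(iii), the equivalence $\theta\colon T'\to\T$ is then equivariant for a homomorphism $\kappa\colon\Delta\to\T(K)$ whose image has order prime to~$p$. Let $P=\ker\kappa$. An element of~$P$ of prime order $\ell\ne p$ acts trivially on~$\T$. By~\eqref{eq:fixed}, it would have a geometric fixed point in~$T'$, which is impossible. So $P$ is a $p$-group. Finally,
\[H^*_\et(T,\cF)=H^*_\Delta(T',\cF_0)=H^*_\Delta(\T,\cF_0)=H^*_\et(\T/\kappa(\Delta),\cF_0^P).\]
The last group is the cohomology of the prime-to-$p$ fundamental group~$\Pi$ of the torus $\T/\kappa(\Delta)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:nearby}]
Apply Theorem~\ref{thm:main} over the completion~$K$ of an algebraic closure. A finitely generated open ideal is defined over a finite extension of the ground field, so the blow-up descends to such an extension. By \cite[3.5]{Ber96}, the stalk of $R^q\Psi(\Z/n)$ at a geometric closed point is the group $H^q_\et(T,\Z/n)$ of the corresponding formal fibre~$T$. The sheaves are constructible, so it suffices to check the assertions at these points, where they follow from~(ii).
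\end{proof}

\begin{rem}
Two questions remain open here. For non-algebraic spaces, we have not shown that the formal fibres are contractible, but only that they are acyclic and simply connected in the sense of~(i). Also, the proof uses an ideal~$\cI$ defined on the whole model. We do not know whether Theorem~\ref{thm:main} holds for every compact strictly analytic space that is reduced and equidimensional.
\end{rem}

\end{document}
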